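\documentclass{article}
\usepackage{amsmath,amssymb,latexsym,amsthm,mathrsfs}

\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{exa}{Example}[section]
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\numberwithin{equation}{section}
\newcommand{\ra}{\rightarrow}
\newcommand{\Fol}{\mbox{\rm F\o l}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\g}{\mathfrak g}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\df}{def}

\begin{document}

\title{The isoperimetric and heat kernel gaps\\ for residually nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a finitely generated residually nilpotent group that is not
virtually nilpotent. We prove that the F\o lner function of $G$ is at least
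exponential and that the probability of return of simple random walk at time
$2n$ is at most $\exp(-cn^{1/3})$. Both bounds are optimal. This establishes
Grigorchuk's gap conjectures for the F\o lner function, the heat kernel and
the spectral density in this class of groups. If some pro-$p$ completion of
$G$ is not $p$-adic analytic, then $|\partial F|\ge |F|/(4+28\log |F|)$ for
every nonempty finite set $F$ in every Cayley graph of $G$.
\end{abstract}

\noindent{\bf Math Subject Classification: 20F69, 60J10, 20F40, 20E18}

\section{Introduction}

\subsection{The invariants $\Phi_G$ and $\Fol_G$}

Let $G$ be a group with a finite symmetric generating set $S$ that contains
the identity $e$. For a finite set $F\subset G$, put
$\partial F=\partial_SF=FS\setminus F$. The F\o lner function of $G$ is
$$\Fol_G(n)=\inf\{|F| : F\neq\emptyset,\ |\partial F|\le |F|/n\},$$
with $\inf\emptyset=\infty$. Let $\mu$ be a symmetric probability measure with
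support $S$ and $\mu(e)\ge 1/2$, and let $P$ be the operator of right
convolution by $\mu$ on $\ell^2(G)$. The return probability and the spectral
density are
$$\Phi_G(n)=\mu^{(2n)}(e),\qquad
\mathcal N_G(\lambda)=\langle \mathbf 1_{[0,\lambda]}(1-P)\delta_e,\delta_e\rangle .$$
For monotone functions, $\phi\simeq\psi$ means that each is bounded by the
other after multiplying values and arguments by constants. In this sense,
$\Fol_G$ and $\Phi_G$ do not depend on the choice of $S$ and $\mu$; for
$\Phi_G$ this is a theorem of Pittet and Saloff-Coste \cite{PSC1}.

If $G$ is virtually nilpotent, with volume growth of degree $D$, then
$\Fol_G(n)\simeq n^D$ and $\Phi_G(n)\simeq n^{-D/2}$. If $G$ has exponential
growth, then
\begin{equation}\label{explike}
\Fol_G(n)\ge e^{cn}\quad\mbox{and}\quad \Phi_G(n)\le \exp(-cn^{1/3})
\end{equation}
for some $c>0$ and all large $n$. See \cite{CSC,VSCC}. These two cases cover
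all solvable groups. For solvable groups of a given derived length, the
fastest decay of $\Phi_G$ occurs on the free solvable groups, where it was
computed by Saloff-Coste and Zheng \cite{SCZ}. The present paper concerns the
opposite question: how slowly can $\Phi_G$ decay when $G$ is not virtually
nilpotent?

\subsection{Residually nilpotent groups}

Groups of intermediate growth exist, but no group is known whose F\o lner
function or return probability lies strictly between the polynomial regime and
(\ref{explike}). Grigorchuk's survey \cite[Section 12]{GriMilnor} states three
gap conjectures. They predict that a finitely generated group that is not
virtually nilpotent satisfies the two bounds in (\ref{explike}) and the
corresponding bound on $\mathcal N_G$. The conjecture for the F\o lner function
implies the better known Gap Conjecture for volume growth, according to which
the growth of such a group is at least $e^{\sqrt n}$.

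The Gap Conjecture for volume growth was proved for residually-$p$ groups by
Grigorchuk \cite{GriHilbert} and extended to residually nilpotent groups using
work of Lubotzky and Mann \cite{LM}; see \cite{GriGap}. Through the
inequalities of \cite{CSC,VSCC}, it yields only
$$\Fol_G(n)\ge e^{c\sqrt n},\qquad \Phi_G(n)\le \exp(-cn^{1/5}).$$
To our knowledge, these were the best published bounds for this class. Erschler
and Zheng \cite{EZ} obtained an exponential lower bound for the F\o lner
functions of the Grigorchuk groups $G_\omega$, using short elements of rigid
vertex stabilizers. Our main result proves the three conjectures for all
residually nilpotent groups.

\begin{theo}\label{th-main}
Let $G$ be a finitely generated residually nilpotent group that is not
virtually nilpotent. There is $c>0$ such that, for all large $n$ and all small
$\lambda>0$,
$$\Fol_G(n)\ge e^{cn},\qquad \Phi_G(n)\le \exp\left(-cn^{1/3}\right),\qquad
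\mathcal N_G(\lambda)\le \exp\left(-c\lambda^{-1/2}\right).$$
\end{theo}

The lamplighter group $(\mathbb Z/p\mathbb Z)\wr\mathbb Z$ is residually-$p$
and satisfies $\Fol_G(n)\simeq e^n$ and $\Phi_G(n)\simeq\exp(-n^{1/3})$
\cite{Ers,PSC2}. Hence the theorem is sharp.

\subsection{An isoperimetric inequality with universal constants}

The essential case of Theorem \ref{th-main} holds with constants that depend
neither on the group nor on the generating set. Logarithms are natural.

\begin{theo}\label{th-univ}
Let $G$ be a finitely generated group. Assume that, for some prime $p$, the
pro-$p$ completion of $G$ is not $p$-adic analytic. Then every nonempty finite
set $F\subset G$ satisfies
$$|\partial F|\ge \frac{|F|}{4+28\log |F|}.$$
Moreover, with $\kappa=\min_{s\in S}\mu(s)$, we have for all $n$
$$\mu^{(2n)}(e)\le 8\exp\left(-\tfrac1{11}(\kappa^2n)^{1/3}\right).$$
\end{theo}

\begin{exa}
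Let $G$ be an infinite finitely generated residually finite group in which
every element has order a power of $p$. Then $G$ embeds in its pro-$p$
completion. This completion is not analytic, because analytic pro-$p$ groups
are linear \cite[Theorem 7.19]{DDMS} and finitely generated linear torsion
groups are finite. Thus Theorem \ref{th-univ} applies to all such groups,
including those of intermediate growth.
\end{exa}

Theorem \ref{th-univ} is deduced from an inequality that is valid in any
finitely generated group, finite or infinite. Let $L_p(G)$ be the graded Lie
algebra of the mod $p$ dimension series of $G$, and let $\g_p(G)$ be the Lie
subalgebra generated by its elements of degree one (see Section
\ref{sec-lie}).

\begin{theo}\label{th-lie}
Let $p$ be a prime and let $m\le \dim\g_p(G)$ be a positive integer. If
$F\subset G$ is finite and nonempty and $|\partial F|\le\eps|F|$, then
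$$|F|\ge\prod_{j=1}^m\left(\frac1p+(2j-1)\eps\right)^{-1}.$$
\end{theo}

\subsection{Other classes of groups}

The gap persists under extensions.

\begin{theo}\label{th-ext}
Let $G$ be a finitely generated group with a series
$$G=G_0\rhd G_1\rhd\dots\rhd G_h=\{e\}$$
in which each factor is finite or residually nilpotent. Then either $G$ is
virtually nilpotent or the conclusions of {\em Theorem \ref{th-main}} hold.
\end{theo}

This applies to every group that is residually solvable of Fitting length at
most $h$, for some fixed $h$: take $G_{i+1}$ to be the intersection of the
lower central series of $G_i$. In particular, it applies to residually
supersolvable groups.

We do not prove the conjectures for all groups. The argument uses one prime at
a time, and it does not cover residually solvable groups of unbounded Fitting
length. For volume growth bounds in that class, and conditional bounds for
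residually finite groups, see \cite{Wil,EM,EMST}.

\subsection{The method}

A standard way to prove that $\Fol_G(n)\ge e^{cn}$ is to exhibit $n$
independent elements of word length $O(n)$. A set with boundary ratio $c/n$ is
almost invariant under each of them, and this forces it to be large. Versions
of this argument appear in \cite{Ers,Gro,SCZ2,EZ}. In a residually nilpotent
group, the natural candidates are commutators of weights $1,\dots,n$. These are
not known to be short enough. Even in a free group, the construction of
Elkasapy and Thom \cite{ET} gives words in the $k$-th term of the lower central
series of length about $k^{1.44}$.

We look for the independent elements in the Lie algebra instead. As in
\cite{GriHilbert,BG}, we pass to the graded group algebra $A$, which is the
restricted enveloping algebra of $L_p(G)$. A F\o lner set becomes a subspace
$V\subset A$ that is almost invariant under the generators $x_1,\dots,x_r$.
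Each bracket with a generator may double the failure of invariance. However,
$k$ brackets with \emph{one and the same} operator multiply it only by $O(k)$.
The new idea is to replace all the generators by the single operator
$$T=\theta+a_1x_1+\dots+a_rx_r,$$
where the $a_i$ are differential indeterminates and $\theta$ is the derivation
of the field they generate. The derivation preserves $V$ exactly, so $T$ almost
preserves it. The iterated brackets of $T$ with $\sum a_ix_i$ are Lie elements,
and they remain linearly independent until they span all of $\g_p(G)$. The
Poincar\'e--Birkhoff--Witt theorem then reduces the problem to counting
lattice points.

The independence statement is a form of the cyclic vector lemma for
differential modules (compare \cite{Katz}), and it resembles the existence of
universal controls \cite{Son}. We give a direct proof in characteristic $p$.
Almost invariant subspaces, and their study through leading monomials, appear
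in \cite{Bar,Gro,DAd}. The final count is a form of the Loomis--Whitney
inequality \cite{LW}.

\subsection{A short guide}

Section 2 reduces Theorem \ref{th-lie} to finite $p$-groups and attaches to a
F\o lner set an almost invariant subcoalgebra of $A$. Section 3 constructs the
independent Lie elements and is the core of the paper. Section 4 completes the
proof of Theorem \ref{th-lie}. Section 5 derives Theorems \ref{th-main},
\ref{th-univ} and \ref{th-ext}. The symmetry of $S$ is not used in Sections
2--4.

\section{F\o lner sets and the graded group algebra}

\subsection{The Lie algebra of a group modulo $p$}\label{sec-lie}

Fix a prime $p$ and write $S=\{e,s_1,\dots,s_r\}$. Let $I$ be the augmentation
ideal of the group algebra $R=\Fp[G]$. The dimension subgroups are
$D_n=\{g\in G: g-1\in I^n\}$. Set
$$L=L_p(G)=\bigoplus_{n\ge1}L_n,\quad L_n=D_n/D_{n+1},\qquad
A=\bigoplus_{n\ge0}I^n/I^{n+1}.$$
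We use the following classical facts, due to Jennings, Lazard and Quillen. See
\cite[Chapters 11--12]{DDMS} and \cite{Qui}.

\begin{enumerate}
\item Each $G/D_n$ is a finite $p$-group, and a surjective homomorphism maps
dimension subgroups onto dimension subgroups. If $G$ is a finite $p$-group,
then $I$ is nilpotent.
\item Commutators and $p$-th powers make $L$ a graded restricted Lie algebra
over $\Fp$. As a restricted Lie algebra, it is generated by $L_1$.
\item The map $gD_{n+1}\mapsto (g-1)+I^{n+1}$ embeds $L$ in $A$ and identifies
$A$ with the restricted enveloping algebra of $L$.
\item The pro-$p$ completion of $G$ is $p$-adic analytic if and only if
$L_n=0$ for some $n$ (Lazard's criterion, \cite[Theorem 11.4]{DDMS}).
\end{enumerate}

The classes $x_i$ of $s_i-1$ span $L_1=I/I^2$. We let $\g=\g_p(G)$ be the
ordinary Lie subalgebra of $L$ generated by $x_1,\dots,x_r$. It is graded, with
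$\g_1=L_1$ and $\g_{n+1}=[\g_n,\g_1]$.

\begin{lem}\label{lem-lazard}
If the pro-$p$ completion of $G$ is not $p$-adic analytic, then $\g_p(G)$ is
infinite dimensional.
\end{lem}
\begin{proof}
Suppose that $\g_n=0$ for $n>c$. By Jacobson's formula for the $p$-th power of
a sum, the iterated $p$-th powers of the elements of a homogeneous basis of
$\g$ span a restricted subalgebra, which must be $L$. These elements have
degrees $kp^i$ with $k\le c$ and $i\ge0$. Hence $L_n=0$ for every prime
$n>\max(c,p)$, and Lazard's criterion applies.
\end{proof}

\subsection{Reduction to finite $p$-groups}

\begin{lem}\label{lem-quot}
Let $\pi:G\ra Q$ be a surjective homomorphism, and let $F\subset G$ be finite
and nonempty with $|FS|\le(1+\eps)|F|$. There is a nonempty set $F'\subset Q$
such that $|F'|\le|F|$ and $|F'\pi(S)|\le(1+\eps)|F'|$.
\end{lem}
\begin{proof}
Put $f(y)=|F\cap\pi^{-1}(y)|$ and $F_t=\{f\ge t\}$ for $t=1,2,\dots$. Then
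$\sum_t|F_t|=|F|$. For $s\in S$ we have
$$f(y\pi(s)^{-1})=|Fs\cap\pi^{-1}(y)|\le|FS\cap\pi^{-1}(y)|.$$
Therefore
$$\sum_t|F_t\pi(S)|=\sum_{y\in Q}\max_{s\in S}f(y\pi(s)^{-1})\le|FS|
\le(1+\eps)\sum_t|F_t|,$$
and one of the nonempty sets $F_t$ has the required properties.
\end{proof}

Suppose that $\dim\g_p(G)\ge m$ and let $Q=G/D_{m+1}$. Then
$\g_p(Q)=\g_1\oplus\dots\oplus\g_m$ as a vector space. Either these $m$
summands are all nonzero, or their sum is all of $\g_p(G)$. In both cases
$\dim\g_p(Q)\ge m$. By Lemma \ref{lem-quot}, it is enough to prove Theorem
\ref{th-lie} for $Q$.

\emph{From now until the end of the proof of Theorem \ref{th-lie}, $G$ is a
finite $p$-group, $1\le m\le\dim\g$, and $F\subset G$ is a nonempty set with
$|FS|\le(1+\eps)|F|$.}

\subsection{From sets to subcoalgebras}

Give $R\otimes R$ the filtration $J_n=\sum_{i+j=n}I^i\otimes I^j$, whose
associated graded algebra is $A\otimes A$. The coproduct $\Delta(g)=g\otimes g$
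maps $I^n$ into $J_n$. It therefore induces an algebra homomorphism
$\Delta:A\ra A\otimes A$. From the identity
$$\Delta(g-1)=(g-1)\otimes1+1\otimes(g-1)+(g-1)\otimes(g-1)$$
we get $\Delta(x)=x\otimes1+1\otimes x$ for every $x\in L$.

For a subspace $W\subset R$, let
$$\gr W=\bigoplus_n\left((W\cap I^n)+I^{n+1}\right)/I^{n+1}\subset A.$$
As $I$ is nilpotent, $\dim\gr W=\dim W$. Let $W$ and $W^+$ be the linear spans
of $F$ and $FS$ in $R$, and put $V=\gr W$ and $V^+=\gr W^+$.

\begin{lem}\label{lem-V}
We have $\dim V=|F|$, and the following properties hold.
\begin{enumerate}
\item[(i)] $V+Vx_1+\dots+Vx_r\subset V^+$ and $\dim(V^+/V)\le\eps|F|$.
\item[(ii)] $\Delta(V)\subset V\otimes V$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $W\subset W^+$. If $w\in W\cap I^n$, then
$w(s_i-1)\in W^+\cap I^{n+1}$. Since $\dim V^+=|FS|$, this proves (i).

Since $W$ is spanned by group elements, $\Delta(W)\subset W\otimes W$. Hence
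$\Delta(V)\subset\gr(W\otimes W)$. The space $\gr(W\otimes W)$ contains
$V\otimes V$, and both have dimension $|F|^2$. They are therefore equal, which
proves (ii).
\end{proof}

\begin{rem}
Property (i) alone gives no lower bound on $\dim V$. For example, the top
degree component of $A$ is a line annihilated by every $x_i$. Property (ii)
records that $V$ comes from a set. Compare Bartholdi's example \cite{Bar} of
small almost invariant subspaces in the group algebra of the lamplighter group.
\end{rem}

\section{Lie elements with small defect}

\subsection{A differential field}

Let $K$ be the field of rational functions over $\Fp$ in the indeterminates
$a_{i,j}$, where $1\le i\le r$ and $0\le j\le m$. Let $\partial_{i,j}$ be the
partial derivative with respect to $a_{i,j}$, and consider the derivation
$$\theta=\sum_{i=1}^r\sum_{j=0}^{m-1}a_{i,j+1}\,\partial_{i,j}.$$
For an $\Fp$-vector space $U$, write $U_K=K\otimes U$. The derivations of $K$
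act on $U_K$ through the first factor. In particular, they act as derivations
of the algebra $A_K$, and they preserve $V_K$ and $\g_K$.

Define
$$X=\sum_{i=1}^r a_{i,0}\,x_i\in\g_K,\qquad
\nabla Y=\theta Y+[Y,X]\quad(Y\in\g_K),$$
and set
$$Y_k=\nabla^kX\in\g_K,\qquad 0\le k\le m-1.$$
By induction, the coefficients of $Y_k$ are polynomials in the $a_{i,j}$ with
$j\le k$.

\begin{exa}
If primes denote $\theta$-derivatives, then
$$Y_0=X,\quad Y_1=X',\quad Y_2=X''+[X',X],\quad
Y_3=X'''+2[X'',X]+[[X',X],X].$$
\end{exa}

\subsection{Linear independence}

\begin{pro}\label{pro-indep}
The elements $Y_0,\dots,Y_{m-1}$ are linearly independent over $K$.
\end{pro}
\begin{proof}
As additive operators on $\g_K$, the partial derivatives and $\nabla$ satisfy
\begin{equation}\label{comm}
[\partial_{i,j},\nabla]=\partial_{i,j-1}\quad(1\le j\le m),\qquad
[\partial_{i,0},\nabla]Y=[Y,x_i].
\end{equation}
Indeed, $[\partial_{i,j},\theta]=\partial_{i,j-1}$ and $\partial_{i,j}X=0$ for
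$j\ge1$, while $[\partial_{i,0},\theta]=0$ and $\partial_{i,0}X=x_i$.

Suppose that, for some $k\le m-1$, the element $Y_k$ lies in the $K$-span $E$
of $Y_0,\dots,Y_{k-1}$. Then $X=Y_0\in E$. Since
$\nabla(fY)=\theta(f)Y+f\nabla Y$ for $f\in K$, the space $E$ is stable under
$\nabla$. It is also stable under each $\partial_{i,k}$, because
$\partial_{i,k}Y_l=0$ for $l<k$.

The commutator of two additive operators that preserve $E$ also preserves $E$.
By (\ref{comm}), $E$ is therefore stable under
$\partial_{i,k-1},\dots,\partial_{i,0}$ in turn, and then under
$Y\mapsto[Y,x_i]$. Thus $E$ contains $x_i=\partial_{i,0}X$ for every $i$, and
it contains all iterated brackets of the $x_i$. It follows that $E=\g_K$. This
is impossible, because $\dim_KE\le k<m\le\dim\g$.
\end{proof}

\subsection{The defect of $Y_k$}

\begin{defin}
The \emph{defect} $\df(Y)$ of $Y\in A_K$ is the codimension in $V_K$ of the
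$K$-subspace $\{v\in V_K: vY\in V_K\}$.
\end{defin}

\begin{pro}\label{pro-defect}
For $0\le k\le m-1$, we have $\df(Y_k)\le(2k+1)\eps|F|$.
\end{pro}
\begin{proof}
For $Y\in A_K$, let $\rho(Y)$ be the operator $v\mapsto vY$ on $A_K$, and put
$$T=\theta+\rho(X).$$
The operator $T$ is not linear over $K$, but it is linear over the subfield
$K^p$ of $p$-th powers. The degree $q=[K:K^p]$ is finite. By Lemma
\ref{lem-V}(i) and the inclusion $\theta V_K\subset V_K$,
\begin{equation}\label{Tinv}
TV_K\subset V_K^+,\qquad \rho(X)V_K\subset V_K^+,\qquad
\dim_{K^p}(V_K^+/V_K)\le q\eps|F|.
\end{equation}

For $Y\in\g_K$ we have $[\theta,\rho(Y)]=\rho(\theta Y)$ and
$[\rho(X),\rho(Y)]=\rho([Y,X])$. Hence $[T,\rho(Y)]=\rho(\nabla Y)$. Iterating
this identity gives
\begin{equation}\label{binom}
\rho(Y_k)=\sum_{l=0}^k(-1)^l\binom kl\,T^{k-l}\rho(X)\,T^l.
\end{equation}

We evaluate (\ref{binom}) by Horner's scheme. Given $v\in V_K$, set $v_0=v$,
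$w_0=\rho(X)v$ and, for $1\le l\le k$,
$$v_l=Tv_{l-1},\qquad w_l=Tw_{l-1}+(-1)^l\binom kl\rho(X)v_l.$$
By (\ref{binom}), $w_k=vY_k$. Consider the list of $2k+1$ vectors
$$v_1,\dots,v_k,\;w_0,w_1,\dots,w_k,$$
each of which is a $K^p$-linear function of $v$. For $0\le t\le2k+1$, let $U_t$
be the $K^p$-subspace of those $v\in V_K$ for which the first $t$ vectors of
the list lie in $V_K$.

If $t\le 2k$ and $v\in U_t$, then the next vector of the list lies in $V_K^+$,
by (\ref{Tinv}). Thus $U_{t+1}$ is the kernel of a $K^p$-linear map from $U_t$
to $V_K^+/V_K$, and
$$\dim_{K^p}(U_t/U_{t+1})\le q\eps|F|.$$
Since $U_0=V_K$, the $K^p$-codimension of $U_{2k+1}$ in $V_K$ is at most
$(2k+1)q\eps|F|$. Finally, $U_{2k+1}$ is contained in the $K$-subspace
$\{v\in V_K: vY_k\in V_K\}$, whose $K^p$-codimension is $q\df(Y_k)$. Dividing
by $q$ completes the proof.
\end{proof}

\section{The isoperimetric inequality}

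\subsection{Leading exponents}

By Proposition \ref{pro-indep}, $L_K$ has a basis $z_1,\dots,z_N$ with
$z_j=Y_{j-1}$ for $1\le j\le m$. The algebra $A_K$ is the restricted enveloping
algebra of $L_K$. By the Poincar\'e--Birkhoff--Witt theorem
\cite[Chapter V]{Jac}, the monomials
$$z^\alpha=z_1^{\alpha_1}\cdots z_N^{\alpha_N},\qquad
\alpha\in\{0,\dots,p-1\}^N,$$
form a basis of $A_K$. Write $|\alpha|=\sum\alpha_i$, and let $\mathbf e_j$ be
the $j$-th coordinate vector. The same theorem gives, modulo the span of the
$z^\beta$ with $|\beta|\le|\alpha|$,
\begin{equation}\label{pbw}
z^\alpha z_j\equiv\begin{cases}
z^{\alpha+\mathbf e_j}&\mbox{if }\alpha_j<p-1,\\
0&\mbox{if }\alpha_j=p-1.\end{cases}
\end{equation}

Order the exponents by $|\alpha|$, and break ties lexicographically. The
\emph{leading exponent} of a nonzero $v\in A_K$ is the largest $\alpha$ such
that $z^\alpha$ occurs in $v$. By Gaussian elimination, the nonzero elements of
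a subspace of dimension $d$ have exactly $d$ distinct leading exponents. Let
$\Omega$ be the set of leading exponents of $V_K$, so that $|\Omega|=|F|$.

\begin{lem}\label{lem-down}
If $\alpha\in\Omega$ and $\alpha_j>0$, then $\alpha-\mathbf e_j\in\Omega$.
\end{lem}
\begin{proof}
Extend $\Delta$ to $A_K$ by linearity. It is multiplicative, and
$\Delta(z_i)=z_i\otimes1+1\otimes z_i$. Hence
$$\Delta(z^\beta)=\sum_{\gamma}\prod_i\binom{\beta_i}{\gamma_i}\;
z^{\beta-\gamma}\otimes z^{\gamma},$$
where $0\le\gamma_i\le\beta_i$ for all $i$. Let $\phi_j$ be the linear form
that extracts the coefficient of $z_j$ in the monomial basis. The operator
$\delta_j=(\mathrm{id}\otimes\phi_j)\circ\Delta$ sends $z^\beta$ to
$\beta_jz^{\beta-\mathbf e_j}$, and to $0$ if $\beta_j=0$. By Lemma
\ref{lem-V}(ii), it preserves $V_K$. If $v\in V_K$ has leading exponent
$\alpha$ and $0<\alpha_j<p$, then $\delta_jv$ has leading exponent
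$\alpha-\mathbf e_j$.
\end{proof}

\begin{lem}\label{lem-proj}
Let $\pi_j$ be the projection that deletes the $j$-th coordinate. For
$1\le j\le m$,
$$|\pi_j(\Omega)|\le\left(\frac1p+(2j-1)\eps\right)|\Omega|.$$
\end{lem}
\begin{proof}
Let $\Omega_j\subset\Omega$ be the set of leading exponents of the subspace
$\{v\in V_K: vz_j\in V_K\}$. By Proposition \ref{pro-defect},
$$|\Omega\setminus\Omega_j|=\df(Y_{j-1})\le(2j-1)\eps|\Omega|.$$
By (\ref{pbw}), if $v$ has leading exponent $\alpha$ and $\alpha_j<p-1$, then
$vz_j$ has leading exponent $\alpha+\mathbf e_j$. Consequently,
\begin{equation}\label{up}
\alpha\in\Omega_j\ \mbox{ and }\ \alpha_j<p-1\quad\Longrightarrow\quad
\alpha+\mathbf e_j\in\Omega.
\end{equation}

In each nonempty fiber of $\pi_j:\Omega\ra\pi_j(\Omega)$, take the element
$\alpha$ with the largest $j$-th coordinate. If $\alpha_j=p-1$, the fiber has
$p$ elements by Lemma \ref{lem-down}. There are at most $|\Omega|/p$ such
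fibers. If $\alpha_j<p-1$, then $\alpha\notin\Omega_j$ by (\ref{up}). There are
at most $(2j-1)\eps|\Omega|$ fibers of this second kind.
\end{proof}

\subsection{Counting}

\begin{proof}[Proof of Theorem \ref{th-lie}]
Let $\xi=(\xi_1,\dots,\xi_N)$ be uniformly distributed on $\Omega$, and let $H$
denote Shannon entropy. Conditioning does not increase entropy, so
\begin{align*}
\log|\Omega|=H(\xi)&=\sum_{j=1}^NH(\xi_j\mid\xi_1,\dots,\xi_{j-1})
\ge\sum_{j=1}^mH(\xi_j\mid\pi_j(\xi))\\
&=\sum_{j=1}^m\big(H(\xi)-H(\pi_j(\xi))\big)
\ge\sum_{j=1}^m\log\frac{|\Omega|}{|\pi_j(\Omega)|}.
\end{align*}
Since $|\Omega|=|F|$, the theorem follows from Lemma \ref{lem-proj}.
\end{proof}

We now drop the assumption that $G$ is a finite $p$-group.

\begin{cor}\label{cor-iso}
Let $G$ be a finitely generated group and $p$ a prime. If $F\subset G$ is
finite and $1\le|F|<(4/3)^{\dim\g_p(G)}$, then
$$|\partial F|>\frac{|F|}{4+28\log|F|}.$$
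\end{cor}
\begin{proof}
Put $\eps=|\partial F|/|F|$, $t=\log|F|/\log(4/3)$ and $m=\lfloor t\rfloor+1$.
Then $t<m\le\dim\g_p(G)$. If $(2m-1)\eps\le1/4$, every factor in Theorem
\ref{th-lie} is at least $4/3$, and we obtain the contradiction
$|F|\ge(4/3)^m>|F|$. Hence
$$\eps>\frac1{4(2m-1)}\ge\frac1{4+8t}.$$
It remains to note that $8/\log(4/3)<28$.
\end{proof}

\begin{rem}
The corollary can be read as a statement about a single scale. If one nonempty
finite set satisfies $|\partial F|\le|F|/(4+28\log|F|)$, then
$\dim\g_p(G)\le\log|F|/\log(4/3)$ for every prime $p$.
\end{rem}

\section{The gap theorems}

\subsection{The logarithmic isoperimetric inequality}

We say that $G$ has \emph{property} (E) if there is a constant $C$ such that
every nonempty finite set $F\subset G$ satisfies
\begin{equation}\label{E}
|\partial F|\ge\frac{|F|}{C\log(2|F|)}.
\end{equation}
This does not depend on $S$. Indeed,
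$\partial_{S^k}F\subset(\partial_SF)S^{k-1}$, so that
$|\partial_{S^k}F|\le|S|^{k-1}|\partial_SF|$. The next two lemmas are standard,
and we include the proofs for completeness.

\begin{lem}\label{lem-E}
A finitely generated group $G$ has property {\em (E)} if it has exponential
growth, or if one of its finitely generated subgroups has property {\em (E)}.
\end{lem}
\begin{proof}
The first statement is due to Coulhon and Saloff-Coste \cite{CSC}. If
$|S^k|\ge2|F|$, averaging over $g\in S^k$ gives an element $g$ with
$|Fg\setminus F|\ge|F|/2$. On the other hand,
$|Fg\setminus F|\le k|\partial F|$. Under exponential growth, we can take
$k\le C\log(2|F|)$.

For the second statement, we may assume that $S$ contains a symmetric
generating set $S'\ni e$ of the subgroup $G'$. Let $F_i$ be the nonempty
intersections of $F$ with the left cosets of $G'$. The sets $\partial_{S'}F_i$
are disjoint subsets of $\partial_SF$. Apply (\ref{E}) in each coset, use
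$|F_i|\le|F|$, and sum over $i$.
\end{proof}

\begin{lem}\label{lem-heat}
Assume {\em (\ref{E})}, and let $\kappa=\min_{s\in S}\mu(s)$ and
$b=\kappa^2/(4C^2)$. Then, for all $n\ge1$,
$$\Fol_G(n)\ge\tfrac12e^{n/C},\qquad
\mu^{(2n)}(e)\le8\exp\left(-(3bn)^{1/3}\right).$$
Moreover, $\mathcal N_G(\lambda)\le\exp(-c\lambda^{-1/2})$ for some $c>0$ and
all small $\lambda>0$.
\end{lem}
\begin{proof}
The first bound is immediate. For the second, we follow the usual argument
based on Nash inequalities \cite{Cou}. Let
$$\mathcal E(f)=\langle(1-P)f,f\rangle
=\frac12\sum_{x,y}|f(xy)-f(x)|^2\mu(y).$$
For every finite set $F$,
$\sum_{x\in F,\,xy\notin F}\mu(y)\ge\kappa|\partial F|$. Cheeger's inequality
(see, e.g., \cite[Section 2]{SCZ2}) and (\ref{E}) show that a function $f$
supported on at most $v$ points satisfies
$$\mathcal E(f)\ge\frac{2b}{\log^2(2v)}\,\|f\|_2^2.$$

Put $u=\mu^{(n)}$, $\sigma_n=\|u\|_2^2=\mu^{(2n)}(e)$ and
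$\ell_n=\log(8/\sigma_n)$. The function $f=\max(u-\sigma_n/4,0)$ is supported
on at most $4/\sigma_n$ points. It satisfies $\|f\|_2^2\ge\sigma_n/2$, because
$u^2\le f^2+\sigma_nu/2$. Since $0\le P\le1$,
$$\sigma_n-\sigma_{n+1}=\langle(1-P^2)u,u\rangle\ge\mathcal E(u)
\ge\mathcal E(f)\ge b\,\sigma_n/\ell_n^2.$$
Hence $\ell_{n+1}\ge\ell_n+b/\ell_n^2$, and so $\ell_{n+1}^3\ge\ell_n^3+3b$.
This gives $\ell_n^3\ge3bn$, which is the second bound.

Finally, the spectral theorem gives
$(1-\lambda)^{2n}\mathcal N_G(\lambda)\le\sigma_n$. For $\lambda\le1/2$, it
follows that
$$\mathcal N_G(\lambda)\le8\exp\left(4n\lambda-(3bn)^{1/3}\right).$$
Take $n=\lfloor\eta\lambda^{-3/2}\rfloor$, where $\eta>0$ is chosen so that
$4\eta<(3b\eta)^{1/3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-univ}]
By Lemma \ref{lem-lazard}, $\g_p(G)$ is infinite dimensional. Hence Corollary
\ref{cor-iso} applies to every nonempty finite set, which gives the
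isoperimetric inequality. In particular, (\ref{E}) holds with $C=28$. The bound
on $\mu^{(2n)}(e)$ follows from Lemma \ref{lem-heat}, since
$4\cdot28^2/3<11^3$.
\end{proof}

\begin{rem}
Applied to the balls $F=S^n$, Theorem \ref{th-univ} gives
$\log^2(2|S^n|)\ge n/28$. Thus it contains Grigorchuk's lower bound
$e^{c\sqrt n}$ on the volume growth of these groups \cite{GriHilbert}.
\end{rem}

\subsection{Residually nilpotent groups and their extensions}

It remains to treat groups whose pro-$p$ completions are all analytic. We
proceed as in the case of volume growth \cite{GriGap}, using the following
results.

\begin{itemize}
\item (Lubotzky--Mann \cite[Lemma 1.7]{LM}.) A finitely generated residually
nilpotent group is linear if its pro-$p$ completion is $p$-adic analytic for
every prime $p$.
\item (Tits, Milnor, Wolf \cite{Tits,Mil,Wolf}.) A finitely generated group of
subexponential growth that is linear or virtually solvable is virtually
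nilpotent.
\item (Rosset \cite{Ros}.) If $G$ is finitely generated and has subexponential
growth, and $G/M$ is solvable, then the normal subgroup $M$ is finitely
generated.
\end{itemize}

\begin{proof}[Proof of Theorems \ref{th-main} and \ref{th-ext}]
Theorem \ref{th-main} is the case $h=1$ of Theorem \ref{th-ext}. By Lemma
\ref{lem-heat}, it suffices to prove that a group $G$ as in Theorem
\ref{th-ext} that does not have property (E) is virtually nilpotent. We argue
by induction on $h$. The case $h=0$ is trivial.

Let $h\ge1$. By Lemma \ref{lem-E}, $G$ has subexponential growth. By Theorem
\ref{th-univ}, all its pro-$p$ completions are $p$-adic analytic. Both
properties pass to the quotient $G/G_1$. If this quotient is residually
nilpotent, it is linear by the theorem of Lubotzky and Mann, and hence
virtually nilpotent. If it is finite, it is virtually nilpotent as well.

Apply Rosset's theorem to the preimage in $G$ of a nilpotent subgroup of finite
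index in $G/G_1$. It shows that $G_1$ is finitely generated. By Lemma
\ref{lem-E}, $G_1$ does not have property (E), so it is virtually nilpotent by
the induction hypothesis.

The groups $G_1$ and $G/G_1$ are now both virtually polycyclic, and therefore
so is $G$. Since $G$ has subexponential growth, it is virtually nilpotent.
\end{proof}

\end{document}
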